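\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf E}\newcommand{\Pb}{\mathbf P}\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}\newcommand{\LC}{\operatorname{LC}}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathrm d}\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1.}}

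\begin{document}
\title{Bulk Universality and Related Properties\\ of Log-Concave Matrix Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the ratios of consecutive eigenvalue spacings have the
Wigner--Dyson statistics for every log-concave law on real symmetric or
hermitian matrices whose mean is bounded and whose covariance is comparable with
that of the Gaussian ensemble (see Theorem \ref{t:main}). In particular, this
holds for a uniformly random point of an arbitrary convex body in isotropic
position. No invariance, independence, decay of correlations or smoothness is
assumed. The proof shows that, after a suitable conditioning, most groups of
neighboring eigenvalues are governed by a block with an almost exact Gaussian
component. We also prove an ergodicity property of the eigenvectors, which is
used in the proof of universality.
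\end{abstract}

\section{Introduction}

Let $\cM$ be the space of $N\times N$ real symmetric ($\beta=1$) or hermitian
($\beta=2$) matrices. We consider random matrices $H\in\cM$ with the law
\begin{equation}\label{law}
Z^{-1}\exp\{-V(H)\}\,dH,
\end{equation}
where $V:\cM\to\R\cup\{+\infty\}$ is an arbitrary convex function of the
entries, which may depend on $N$ in any way. Denote by $G$ the GOE or GUE
matrix, with density proportional to $\exp\{-\beta N\Tr G^2/4\}$. Our only
further assumption is that, for some $K$ independent of $N$,
\begin{equation}\label{cond}
K^{-1}\Cov(G)\le\Cov(H)\le K\Cov(G),\qquad N^{-1}\Tr(\E H)^2\le K,
\end{equation}
where the covariances are quadratic forms on $\cM$. Every law \eqref{law} can be
brought to this form by an affine map of $\cM$. Some such condition is needed,
since almost diagonal Gaussian matrices have Poisson statistics.

The universality conjecture says that local eigenvalue statistics depend only on
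$\beta$. The known proofs use a particular structure of the law. For unitary
invariant matrix models the structure is the explicit joint density of
eigenvalues \cite{PS97,DKMVZ}. Pastur and Shcherbina \cite{PS08}, whose paper is
our starting point, showed that little smoothness of the potential is needed;
see \cite{LL,BEY} for rougher potentials and for general $\beta$. For Wigner
matrices the structure is the independence of entries \cite{Jo,ESY,TV}. Dependent
entries have been treated when correlations decay \cite{EKS}, for weakly coupled
several-matrix models \cite{FG}, and for polynomials in Wigner matrices
\cite{GHW}, the last by means of the loop equations of \cite{BH}. Log-concave
ensembles have been studied under the additional assumption of independent
columns or of sign symmetries \cite{PP,AC,BX,CL}. We know of no result on local
statistics for the general class \eqref{law}--\eqref{cond}.

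In this paper we show that convexity alone implies universality: the empirical
distribution of the ratios of consecutive spacings converges to that of the sine
process. The class contains invariant ensembles with convex potentials, Wigner
matrices with log-concave entries, and uniform measures on polytopes and on unit
balls of norms, as soon as \eqref{cond} holds. In this generality there is no
formula for the density of states, no local law is available, and the density
\eqref{law} may have hard walls.

The proof has three parts. We observe $H$ through Gaussian noise and ask in which
directions the conditional law of $H$ has less than the full Gaussian variance.
First, convexity confines these directions, up to a small error, to a subspace
that has small dimension and carries little information about $H$. Second, such
a subspace is almost orthogonal to the matrices that nearly commute with $H$.
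This gives one good macroscopic scale near almost every energy. Third, we cut the
conditional law at that scale into flat log-concave pieces, and repeat the
argument on a piece to reach the scale of the spacing in one step.

We use the recently proved Kannan--Lov\'asz--Simonovits (KLS) inequality
\cite{BKL,BK}, the stochastic localization of Eldan \cite{El}, and the
universality of deformed Gaussian ensembles \cite{LSY}. The cutting procedure is
the bisection method of \cite{GM,LS}; compare \cite{EKZ}. Lemma \ref{l:walls} is
in the spirit of the Sudakov minoration, and Lemma \ref{l:split} is a mean square
form of the splitting theorems of \cite{DF,CF}. The principle that approximate
commutation costs entropy comes from Voiculescu's theory of free entropy
\cite{Vo}.

The paper is organized as follows. Section 2 deals with the global regime and
contains the first two parts. Section 3 deals with the local regime. In each
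section the lemmas are proved in the last subsection.

\section{Global regime}

\subsection{Generalities}

We write $\tau=N^{-1}\Tr$, $\langle A,B\rangle=\tau(A^*B)$,
$\|A\|_q=(\tau|A|^q)^{1/q}$, and $\|A\|$ for the operator norm. For this scalar
product the covariance of $G$ is $\sigma^2$ times the identity, where
$\sigma^2=2/\beta N^2$. For linear maps $\cR,\cT$ defined on $\cM$, subspaces
$L\subset\cM$ and the mutual information $I$ we use the normalizations
\begin{gather*}
\tr\cR=\sigma^2\operatorname{Trace}\cR,\qquad
\|\cT\|_*^2=\tr\cT^*\cT=\E\|\cT G\|_2^2,\\
\dd(L)=\sigma^2\dim L,\qquad\cI=\sigma^2I,\qquad\Sigma(H)=\sigma^{-2}\Cov(H).
\end{gather*}
The map $h\mapsto ahb$ has $\|\cdot\|_*^2\le2\|a\|_2^2\|b\|_2^2$. The orthogonal
projection on $L$ is $\Pi_L$. If $E$ is a subspace of $\R^N$ or $\mathbb C^N$
with projection $P_E$, we put $\cP_Eh=P_EhP_E$. For an interval $I$, or a set $J$
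of labels of the eigenvalues $\lambda_1<\dots<\lambda_N$, the symbols $\cP_I$ and
$\cP_J$ refer to the corresponding spectral subspace of $H$. We write
$I(x,\ell)=(x-\ell,x+\ell)$, and $aI$ for the concentric dilate of $I$. The
notation $a\lesssim b$ means $a\le Cb$, with $C$ depending only on $K$ unless
stated otherwise. We often use that a cover by intervals has a subcover with
overlap at most two.

A law belongs to $\LC(s)$ if it has the density
$\exp\{-\|h\|_2^2/2s\sigma^2-V(h)\}$, with $V$ convex, on some affine subspace of
$\cM$. We will need the following known facts.

\begin{proposition}\label{p:tools}
(i) \cite{BKL,BK} An isotropic log-concave vector in $\R^m$ has Poincar\'e
constant at most an absolute constant. Hence \cite[Theorem 4.1]{CFP} the sum of
$\nu$ independent copies divided by $\sqrt\nu$, denoted $S$, can be coupled with
a standard Gaussian vector $Z$ so that $\E|S-Z|^2\lesssim m/\nu$.

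(ii) \cite{Ca} A law in $\LC(s)$ is that of $\Xi(\sqrt sG)$, where the derivative
of $\Xi$ is symmetric and $0\le D\Xi\le1$. In particular
$\E\|\Psi-\E\Psi\|_2^2\le s\E\|D\Psi\|_*^2$ for matrix valued $\Psi$, and functions
that are Lipschitz for $\|\cdot\|$ have Gaussian tails on the scale $\sqrt{s/N}$.

(iii) (Talagrand's inequality \cite{OV}.) Let the law of $H$ given $\cF$ be in
$\LC(s)$, and let $A$ be a random variable. Then there is $H'$ with the same
conditional law, conditionally independent of $A$ given $\cF$, such that
$\E\|H-H'\|_2^2\le2s\,\cI(A;H|\cF)$.

(iv) (See \cite{El,KP}.) Let $H$ be log-concave, let $H_t=H+W_t$, where $W$ is an
independent Brownian motion with $W_1$ distributed as $G$, and let
$\cF_t=\sigma(H_u,u\ge t)$. The law of $H$ given $\cF_t$ is in $\LC(t)$, so
\[
\cC_t=t^{-1}\Sigma(H|\cF_t),\qquad\cB_t=1-\cC_t
\]
lie between $0$ and $1$. As $t$ decreases, $\E\{H|\cF_t\}$ and
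$t^{-1}(H_t-\E\{H|\cF_t\})$ are continuous martingales, with diffusion
coefficients $\cC_t$ and $t^{-1}\cB_t$ relative to a copy of $W$. If $H\in\LC(s)$,
then $(1+t/s)\cC_t\le1$ and $\E(1+t/s)\cC_t\ge s^{-1}\Sigma(H)$.
\end{proposition}

All our assertions can be proved along subsequences. By \eqref{cond} and (i) we
may therefore assume that the Normalized Counting Measure of $H$ converges in
probability to a non random probability measure $\mu$. Set
\[
r(\lambda)=\frac{\ell}{\lambda-x-i\ell},\qquad
p=p(x,\ell)=\int|r|^2d\mu,\qquad q=q(x,\ell)=\int|r|^4d\mu .
\]
In matrix formulas $r$ means $r(H)$; thus $\|r\|_2^2\to p$ in probability. We have
\begin{equation}\label{dlogp}
\partial\log p/\partial\log\ell=2-2q/p .
\end{equation}
A sequence of random matrices $y\in\cM$ is called \emph{near-diagonal} if, for
every bounded Lipschitz $f$,
\[
\E\|[f(H),y]\|_2^2\to0,\qquad\E|\tau(f(H)y)|\to0 .
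\]
Thus $y$ almost commutes with $H$, but is orthogonal to the functions of $H$.

\subsection{Basic results and their proof}

\begin{theorem}\label{t:erg}
Assume \eqref{law}--\eqref{cond}, and let $y$ be near-diagonal with
$\E\|y\|_4^4=O(1)$. If $A\in\cM$ is random, $\E\|A\|_2^2=O(1)$ and $\cI(A;H)\to0$,
then $\E\langle A,y\rangle\to0$. If $L$ is a random subspace with
$\E\dd(L)+\cI(L;H)\to0$, then $\E\|\Pi_Ly\|_2^2\to0$.
\end{theorem}

For non random $A$ this is a form of quantum ergodicity: near the diagonal, the
matrix of $A$ in the eigenbasis of $H$ is asymptotically a function of $H$.

\begin{theorem}\label{t:win}
Assume \eqref{law}--\eqref{cond} and let $\delta_0\in(0,1)$. For $\mu$-almost every
$x_0$ and every $\eps>0$ there are arbitrarily small $\ell_0$ and $s$ such that,
with $I=I(x_0,\ell_0)$ and $p_0=p(x_0,\ell_0)$, we have along a subsequence
\begin{equation}\label{win}
\mu(I)\ge p_0/72,\qquad\delta_0/9\le sp_0/\ell_0^2\le\delta_0,\qquad
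\E\tr(\cP_{5I}\cB_s)\le\eps p_0^2 .
\end{equation}
\end{theorem}

The proofs use five lemmas. The first one locates the loss of variance.

\begin{lemma}\label{l:walls}
Let $X\in\R^m$ have density $\exp\{-\kappa|x|^2/2-V(x)\}$, with $V$ convex and
$\kappa\in\{0,1\}$. Let $\Sigma=\Cov X$ and
$m-\kappa\operatorname{Trace}\Sigma\le\varpi m$, $\varpi>0$. Let $X_t$ be $X$ plus a
standard Brownian motion, $\cB_t=1-t^{-1}\Cov(X|X_t)$, and let $U$ be spanned by
the eigenvectors of $\Sigma$ with eigenvalues at least $c_0$. For any integer
$\nu\ge1$ and any $0<t_1<t_2$ there are subspaces $L_t\subset U$, depending on
$X_t$ and on an independent Gaussian vector, such that for $t_1\le t\le t_2$
\begin{gather*}
\E\dim L_t\lesssim m\nu^{-1/2},\qquad I(L_t;X_t)\lesssim m\nu^{-1},\\
\E\int_{t_1}^{t_2}\|\cB_t\Pi_{U\ominus L_t}\|_{HS}^2\frac{dt}{t^2}
\lesssim m\Big(\frac{\varpi^2\nu^2}{c_0}+\kappa t_2\Big).
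\end{gather*}
\end{lemma}

For $X=H/\sigma$, $\kappa=0$, $\varpi=1$, $c_0=K^{-1}$ this gives
\begin{equation}\label{walls}
\E\dd(L_t)+\cI(L_t;H)\lesssim\nu^{-1/2},\qquad
\E\int_{t_1}^{t_2}\|\cB_t\Pi_{L_t}^\perp\|_*^2\,\frac{dt}{t^2}\lesssim\nu^2 .
\end{equation}

\begin{lemma}\label{l:rep}
Let $H,H'$ be independent, with the same law in $\LC(t)$, and let $E$ be the
spectral subspace of $H'$ for $I(x,5\ell)$. Then
\[
\E\|r(H)-r(H')\|_2^2+\E\tau\big(P_E^\perp\one_{I(x,4\ell)}(H)\big)
\lesssim t\ell^{-2}\,\E\|r\|_2^4 .
\]
\end{lemma}

\begin{lemma}\label{l:quant}
Let $L$ and $y$ be random, $\E\dd(L)\le d$, $\E\|y\|_2^2\le a$, and $\alpha>0$.
There is a random $A\in\cM$ such that
\[
\E\langle A,y\rangle=\E\|\Pi_Ly\|_2^2,\quad\E\|A-\Pi_Ly\|_2^2\le\alpha^2a,\quad
\cI(A;H)\le\cI(L;H)+\tfrac d2\log(1+\alpha^{-2}).
\]
The same holds with both informations conditioned on a $\sigma$-field.
\end{lemma}

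The next lemma says that a matrix correlated with a near-diagonal one produces
directions of very small conditional variance. For $A\in\cM$ put
\begin{equation}\label{QPT}
Q=rAr,\qquad\Phi=r[A,r]r,\qquad\cT h=Qhr^2-r^2hQ .
\end{equation}
If $\|A\|\le\Lambda$, then $\|\cT h\|_2\le2\Lambda\|rhr\|_2$. Replacing $H$ by $H'$
changes $\Phi$ and $\cT$ by at most
\begin{equation}\label{stab}
C\Lambda\ell^{-1}\|H-H'\|_2\quad\text{and}\quad
C\Lambda\ell^{-1}\|H-H'\|_2\,(\|r(H)\|_2+\|r(H')\|_2)
\end{equation}
in the norms $\|\cdot\|_2$ and $\|\cdot\|_*$ respectively.

\begin{lemma}\label{l:freeze}
Let $I=I(x_0,\ell_0)$, $p_0=p(x_0,\ell_0)$, $\|A\|\le\Lambda$ and $\delta\in(0,1)$.

(i) Let $y=\cP_{2I}y$ be near-diagonal, and suppose that
$\E\|A\|_2^2\le\Lambda p_0$, $\E\|y\|_4^4\le\Lambda p_0$ and
$\E\langle A,y\rangle\ge p_0/\Lambda$. There is $c=c(\Lambda)>0$ such that for every
$k\ge k(\delta,\Lambda)$ there is a set
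$\Omega\subset\overline{2I}\times[e^{-4k}\ell_0,e^{-k}\ell_0]$ with
$\int_\Omega\mu(dx)d\ell/\ell\ge ckp_0$ on which, uniformly along a subsequence,
\begin{equation}\label{Omega}
q\ge cp,\qquad p\ge cp_0\ell/\ell_0,\qquad\E\|\cT\|_*^2\ge cp^2,\qquad
\E\|\Phi\|_2^2\le\delta^2p .
\end{equation}

(ii) Let $t=\delta\ell^2/p$, let $A$ be $\cF$-measurable, and let the law of $H$
given $\cF$ be in $\LC(t)$, with $\Sigma(H|\cF)=t\cC$. If
$\E\|\Phi\|_2^2\le4\delta^2p$, then $\E\|\cT\cC^{1/2}\|_*^2\le C(\Lambda)\delta p^2$
for large $N$.
\end{lemma}

\begin{lemma}\label{l:band}
Let $S$ be bounded, let $\ell(x)$, $x\in S$, take values in a compact subset of
$(0,\infty)$, and let $p_x=p(x,\ell(x))\ge p_*>0$. Put $\cR_xh=|r|^2h|r|^2$ and
$\cR=\int_S\cR_xp_x^{-2}\mu(dx)$. Let $0\le\cR'\le\cR$ be random and
$y=\cR'^{1/2}G$, with $G$ independent of everything else. Then for large $N$
\[
\E\|y\|_4^4\lesssim1,\quad\E\|\cR'\|_*^2\lesssim\frac1{p_*},\quad
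\E\|[H,y]\|_2^2\lesssim\sup_S\frac{\ell(x)^2}{p_x},\quad
\E|\tau(f(H)y)|\lesssim\frac{\|f\|_\infty}{Np_*}.
\]
\end{lemma}

\pf{Theorem \ref{t:erg}} The second assertion follows from the first and Lemma
\ref{l:quant}. Suppose that the first fails, say $\E\langle A,y\rangle\ge c_0>0$
along a subsequence. Truncating the eigenvalues of $A$ at $\pm\Lambda$ changes
this quantity by $O(\Lambda^{-1/2})$. We may also replace $y$ by
$\phi(H)y\phi(H)$, with a wide Lipschitz cutoff $\phi$. Then Lemma
\ref{l:freeze}(i) applies for some fixed $I$ and $\Lambda$. In this proof the
constants may depend on these data, but not on the parameters $\delta,\nu,k$. We
take $\delta$ small, then $\nu$, then $k$, and then $N$ large.

Apply Proposition \ref{p:tools}(iii) with $\cF=\cF_1$. Since $\cI(A;H)\to0$, the
bounds \eqref{Omega} persist for $H'$ by \eqref{stab}, up to a factor $2$. We
rename $H'$ as $H$. Then, for $s\le1$, adjoining $A$ to $\cF_s$ does not change
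the conditional law of $H$.

\emph{Step 1: an almost frozen matrix.} On $\Omega$ put $s=\delta\ell^2/p$. By
\eqref{dlogp} and \eqref{Omega}, $ds/s\gtrsim d\ell/\ell$, $p\gtrsim s$, and
$\delta e^{-8k}\lesssim s\lesssim\delta e^{-k}$. Let $S_s$ be the set of $x$ for
which $s$ arises from a point $(x,\ell)\in\Omega$. It follows that
$\mu(S_s)\gtrsim1$ on a set of $s$ of logarithmic measure $\gtrsim k$. By
\eqref{walls} this set contains an $s$ with
$\E\|\cB_s\Pi_L^\perp\|_*^2\lesssim\nu^2s/k$, where $L=L_s$. Put
\[
\cR'=\int_{S_s}\cT_x^*\cT_x\,p_x^{-2}\mu(dx)\le4\Lambda^2\cR,\qquad
y_1=\cR'^{1/2}G .
\]
By \eqref{Omega}, Lemma \ref{l:freeze}(ii) and Lemma \ref{l:band},
\[
\E\|y_1\|_2^2\gtrsim1,\quad\E\|y_1\|_4^4\lesssim1,\quad
\E\|\cC_sy_1\|_2^2\lesssim\delta,\quad\E\|[H,y_1]\|_2^2\lesssim e^{-k},\quad
\E|\tau(y_1)|\to0 .
\]
Moreover
$\E\|\Pi_L^\perp\cB_sy_1\|_2^2\le\E\|\cR'\|_*\|\cB_s\Pi_L^\perp\|_*\lesssim\nu k^{-1/2}$.
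Since $\cB_s+\cC_s=1$, we get $\E\|\Pi_L^\perp y_1\|_2^2\lesssim\delta$.

Apply Lemma \ref{l:quant} to $y_1$ with $\alpha^2=\delta$, and truncate the
eigenvalues of the resulting matrix at $\pm\delta^{-1/2}$. Truncation is
$1$-Lipschitz for $\|\cdot\|_2$, so we obtain $A_1$ with
$\E\|A_1-y_1\|_2^2\lesssim\delta$. Consequently
\begin{equation}\label{A1}
\E\|A_1\|_4^4\lesssim1,\quad\E\|A_1-\tau(A_1)\|_2^2\gtrsim1,\quad
\E\|[A_1,H]\|_1\lesssim\sqrt\delta,\quad\cI(A_1;H)\le\delta .
\end{equation}

\emph{Step 2: such a matrix cannot exist.} By \eqref{walls} and
$\|\cB_t\|_*^2\le\|\cB_t\Pi_{L_t}^\perp\|_*^2+\dd(L_t)$, for any $c_1>0$ there is
$s_0$, in a compact subset of $(0,1)$ depending only on $c_1$, with
$\E\|\cB_{s_0}\|_*^2\le c_1$. Use a new Brownian motion, and let $H'$ be given by
Proposition \ref{p:tools}(iii) for $A_1$ and $\cF_{s_0}$. Let $H''$ be a further
conditionally independent sample. Then $\E\|[A_1,H'-H'']\|_1\lesssim\sqrt\delta$.
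The difference $H'-H''$ is a sum of two matrices distributed as $\sqrt{s_0}G$, so
$\E\|[A_1,H'-H'']\|_4^4\lesssim1$. H\"older's inequality gives
\[
\E\|[A_1,H'-H'']\|_2^2\lesssim\delta^{1/3}.
\]
On the other hand, with $\mathcal Ah=[A_1,h]$, the left side equals
\[
2s_0\E\tr\mathcal A^*\mathcal A(1-\cB_{s_0})\ge
2s_0\E\big\{2\|A_1-\tau(A_1)\|_2^2-C\|A_1\|_4^2\|\cB_{s_0}\|_*\big\}.
\]
By \eqref{A1} this is $\gtrsim s_0$ for a small $c_1$ independent of $\delta$. For
small $\delta$ we have a contradiction. \qed

\pf{Theorem \ref{t:win}} The sets
$S=\{|x|\le\Lambda:\ p(x,\ell)\ge\ell/\Lambda\text{ for }\ell\le1\}$ exhaust $\mu$
as $\Lambda\to\infty$. Fix $\Lambda$; constants may now depend on $\Lambda$ and
$\delta_0$. For $x\in S$ define $\ell(x,s)$ by $sp/\ell^2=\delta_0$. For small $s$
we have $p\gtrsim s$ and $s\lesssim\ell\lesssim\sqrt s$. Let
$\Delta_k=[\delta_0e^{-8k},\Lambda e^{-k}]$ and
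$b_N(x,s)=p^{-2}\E\tr(\cR_x\cB_s)$. We claim that
\begin{equation}\label{bN}
\lim_{k\to\infty}\limsup_{N\to\infty}\frac1k\int_{\Delta_k}\frac{ds}s
\int_Sb_N(x,s)\mu(dx)=0 .
\end{equation}
Take $L_s$ from \eqref{walls} with $\nu=\lfloor k^{1/4}\rfloor$. The inner integral is
\[
\E\tr\cR\cB_s\le2\E\tr\cR\Pi_{L_s}+2\E\|\cR\|_*\|\cB_s\Pi_{L_s}^\perp\|_* .
\]
By Lemma \ref{l:band} the last term contributes $O(\nu k^{-1/2})$ to \eqref{bN}.
The first term is $2\E\|\Pi_{L_s}y\|_2^2$ with $y=\cR^{1/2}G$. If it did not tend to
zero uniformly in $s\in\Delta_k$, we could choose $k_i\to\infty$,
$s_i\in\Delta_{k_i}$ and sufficiently large $N_i$ along which it stays positive.
By Lemma \ref{l:band}, $y$ is near-diagonal along this sequence, contrary to
Theorem \ref{t:erg}. This proves \eqref{bN}.

Let $x\in S$. As $\ell$ runs through $[e^{-4k},e^{-k}]$, $\log p$ increases by at most
$4k+O(1)$. By \eqref{dlogp}, $\int(q/p)\,d\ell/\ell\ge k-O(1)$ over this range.
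Hence $q\ge p/4$ on a set of logarithmic measure at least $k/5$. The corresponding
values of $s$ lie in $\Delta_k$ and have logarithmic measure at least $k/10$. By
\eqref{bN} and Fatou's lemma, for almost every $x\in S$ there are arbitrarily
small $s$ with $q\ge p/4$ and $\liminf_Nb_N(x,s)$ arbitrarily small. Put $x_0=x$
and $\ell_0=3\ell$. Then $p\le p_0\le9p$, $q\le\mu(I)+p/9$ and
$\cP_{5I}\lesssim\cR_x$, and \eqref{win} follows. \qed

\subsection{Auxiliary results}

\pf{Lemma \ref{l:walls}} We first replace $X$ by $X_\epsilon$ and $\kappa$ by
$\kappa/(1+\kappa\epsilon)$, with $\epsilon<t_1$ very small. Then $V$ is smooth with
bounded Hessian, and integration by parts gives
\[
\E\langle\nabla V(X),X-\E X\rangle=m-\kappa\operatorname{Trace}\Sigma\le2\varpi m .
\]
By Proposition \ref{p:tools}(iv), $Y_t=\E\{\nabla V(X)|\cF_t\}$, $t\ge t_1$, is a
martingale whose diffusion coefficient $\mathcal H_t$ is symmetric and satisfies
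$\|\mathcal H_t-t^{-1}\cB_t\|\le\kappa$. Put
\[
V_1(x)=\frac{V(\E X+\Sigma^{1/2}x/\sqrt\nu)-\E V(X)}{\varpi\nu},\qquad
a_t=\sqrt{u_\nu}\,\Sigma^{1/2}Y_t,\qquad u_\nu=\varpi^{-2}\nu^{-3}.
\]
Let $V_1^*$ be the Legendre transform. The equality case of Young's inequality and
Jensen's inequality give $\E V_1^*(a_t)\le2m/\nu$. Let $(S,Z)$ be the coupling of
Proposition \ref{p:tools}(i) for $\Sigma^{-1/2}(X-\E X)$, independent of everything
else. By convexity, $\E V_1(S)\le0$. Consider
\[
\Psi(b)=\sup_x\{\langle b,x\rangle-|x|^2/2-V_1(x)\},\qquad0\le\nabla^2\Psi\le1 .
\]
For $b=Z+a_t$ the supremum is attained at $\xi=\nabla\Psi(b)$. Comparing with
$x=S$, we find
\[
\frac{|Z|^2-|S-Z|^2}2+\langle a_t,S\rangle-V_1(S)\le\Psi(Z+a_t)
\le\frac{|Z|^2-|\xi-Z|^2}2+V_1^*(a_t).
\]
Taking expectations,
\begin{equation}\label{Psi}
\E|\xi-Z|^2\lesssim m/\nu,\qquad|\E\Psi(Z+a_t)-m/2|\lesssim m/\nu .
\end{equation}
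These bounds have three consequences.

First, Gaussian integration by parts gives
$\E\operatorname{Trace}(1-\nabla^2\Psi(Z+a_t))=\E\langle Z,Z-\xi\rangle\lesssim m\nu^{-1/2}$.
So the span $D_t$ of the eigenvectors of $\nabla^2\Psi(Z+a_t)$ with eigenvalues
below $1/2$ has expected dimension $\lesssim m\nu^{-1/2}$.

Second, $b-\nabla\Psi(b)$ estimates $a_t$ from $b$ with error $Z-\xi$. Thus the
minimal mean square error $e(u)$ of estimating $\Sigma^{1/2}Y_t$ from
$\sqrt u\,\Sigma^{1/2}Y_t+Z$ satisfies $u_je(u_j)\lesssim m/j$ for every integer
$j\ge1$. The function $e$ is decreasing, and
$I(Z+a_t;a_t)=\frac12\int_0^{u_\nu}e(u)\,du$ by \cite{GSV}. Hence
$I(Z+a_t;a_t)\lesssim\sum_{j\ge\nu}m/j^2\lesssim m/\nu$.

Third, It\^o's formula for $a\mapsto\E_Z\Psi(Z+a)$ and \eqref{Psi} give
\[
u_\nu\,\E\int_{t_1}^{t_2}\|\mathcal H_t\Sigma^{1/2}\Pi_{D_t}^\perp\|_{HS}^2\,dt
\lesssim m/\nu .
\]
Put $L_t=\Pi_U\Sigma^{-1/2}D_t$. If $h\in U\ominus L_t$, then $\Sigma^{-1/2}h\perp D_t$
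and $|\Sigma^{-1/2}h|^2\le|h|^2/c_0$. The lemma follows. \qed

\pf{Lemma \ref{l:rep}} Let $\phi$ be $r$, or the piecewise linear function equal to
$1$ on $I(x,4\ell)$ and to $0$ outside $I(x,5\ell)$. Its divided differences are
$\lesssim\ell^{-1}|r(\lambda)r(\lambda')|$. Hence
$\|D\phi(H)\|_*\lesssim\ell^{-1}\|r\|_2^2$, and the Poincar\'e inequality bounds
$\E\|\phi(H)-\phi(H')\|_2^2$. In the second case $P_E^\perp\phi(H')=0$. \qed

\pf{Lemma \ref{l:quant}} Take $A=\Pi_L(y+\alpha\sqrt{a/d}\,G)$ with an independent
$G$. Given $L$, the capacity bound for the Gaussian channel applies in dimension
$\dim L$. This bound is increasing and jointly concave in the dimension and the
power, so we can average it over $L$. \qed

\pf{Lemma \ref{l:freeze}} Constants in this proof depend on $\Lambda$.

(i) Along a subsequence, for continuous compactly supported $\phi$,
\[
\E\tau(Ay\phi(H))\to\int\phi g_1\,d\mu,\qquad
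\E\tau(y^2\phi(H))\to\int\phi g_2\,d\mu .
\]
Absolute continuity follows from the bound on $\|y\|_4$. The densities are real
and vanish outside $\overline{2I}$, and $g_1^2\lesssim g_2$,
$\int g_2^2d\mu\lesssim p_0$, $\int g_1d\mu\gtrsim p_0$. So for suitable constants
the set $S=\{g_1\ge c_1,\ g_2\le C_1\}$ has $\mu(S)\asymp p_0$. Define $p^S,q^S$ as
$p,q$, with $\mu$ restricted to $S$.

Test $Q$ against $z=r\phi(H)yr$. Since $y$ is near-diagonal,
$\E\langle Q,z\rangle\to\int|r|^4\phi g_1d\mu$,
$\E|\langle r^2,z\rangle|\to0$ and $\E\|z\|_2^2\to\int|r|^4\phi^2g_2d\mu$. Letting
$\phi$ approximate $\one_S$, we get
$\liminf\E\operatorname{dist}^2(Q,\mathbb Cr^2)\gtrsim q^S$. A Gaussian computation
gives $\|\cT\|_*^2=2\|r^2\|_2^2\operatorname{dist}^2(Q,\mathbb Cr^2)+O(N^{-1})$. Thus
\begin{equation}\label{Tlow}
\liminf\E\|\cT\|_*^2\gtrsim(q^S)^2 .
\end{equation}

By a covering argument, for $x\in S$ outside a set of measure $\mu(S)/4$ we have
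$p^S\gtrsim p_0\ell/\ell_0$ for all $\ell\le\ell_0$. For such $x$, \eqref{dlogp}
for $p^S$ shows, as in the proof of Theorem \ref{t:win}, that $q^S\ge p^S/4$ on a
subset of $[e^{-4k}\ell_0,e^{-k}\ell_0]$ of logarithmic measure at least $k/5$.

Divide the line into cells of length $\ell$. Since $p^S(x,\ell)$ is at least half
of the mass of $S$ in the cell of $x$, we have for $\ell\le\ell_0$
\begin{equation}\label{cell}
\int_S|r(\lambda)|^2\frac{\mu(dx)}{p^S}\lesssim
\frac{\ell_0^2}{\ell_0^2+(\lambda-x_0)^2},\qquad
\int_S|r(\lambda)r(\lambda')|^2\frac{\mu(dx)}{p^S}\lesssim
\frac{\ell^2}{\ell^2+(\lambda-\lambda')^2}.
\end{equation}
The first bound gives $\int_S(p/p^S)\,d\mu\lesssim p_0$ for each $\ell$. In the
eigenbasis of $H$ the entries of $\Phi$ are $r_ir_j(r_j-r_i)A_{ij}$, and
$|r_i-r_j|\le\min(2,|\lambda_i-\lambda_j|/\ell)$. So the second bound gives
\[
\int_0^{\ell_0}\frac{d\ell}\ell\int_S\E\|\Phi\|_2^2\,\frac{\mu(dx)}{p^S}
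\lesssim\E\|A\|_2^2\lesssim p_0 .
\]
The expectations in \eqref{Omega} are equicontinuous in $(x,\ell)$, so we may assume
that they converge locally uniformly. By Markov's inequality we can discard a set
of measure $k\mu(S)/10$, for $k$ large, so that $p\lesssim p^S$ and
$\lim\E\|\Phi\|_2^2\le\delta^2p/2$ on the rest. Together with \eqref{Tlow} this
proves (i).

(ii) Differentiating $\Phi$ in $H$ we find
$D\Phi[h]=-\ell^{-1}(\cT h+rh\Phi+\Phi hr)$. Let $\bar\cT=\E\{\cT|\cF\}$. By Lemma
\ref{l:rep}, $\E\|\cT-\bar\cT\|_*^2\lesssim\delta p^2$. The Poincar\'e inequality shows
that the mean conditional variance of $\Phi+\ell^{-1}\bar\cT H$ is
$\lesssim t\ell^{-2}\delta p^2$. That of $\Phi$ is at most
$4\delta^2p=4t\ell^{-2}\delta p^2$. The conditional variance of $\ell^{-1}\bar\cT H$
equals $t\ell^{-2}\|\bar\cT\cC^{1/2}\|_*^2$, and (ii) follows. \qed

\pf{Lemma \ref{l:band}} Let $\Theta(\lambda)=\int_S|r(\lambda)|^2p_x^{-1}\mu(dx)$. The
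function $|r|^2$ is a mixture of indicators of intervals centered at $x$. Hence, for
$\phi\ge0$, $\int\Theta\phi\,d\mu$ is at most the integral of the centered maximal
function of $\phi$ with respect to $\mu$. On the line this maximal operator is
bounded in $L^2(\mu)$, uniformly in $\mu$. So $\int\Theta^2d\mu\lesssim1$.

In the eigenbasis of $H$ the map $\cR$ multiplies the $(i,j)$ entry by
$R(\lambda_i,\lambda_j)$, where $R(\lambda,\lambda')\le\Theta(\lambda)/p_*$ and
$\int R(\lambda,\lambda')\mu(d\lambda')=\Theta(\lambda)$. This gives the second bound.
By Jensen's inequality it suffices to prove the others for $\cR'=\cR$, when the
entries of $y$ are independent Gaussians. Then
$\E\tau y^4\to2\int\Theta^2d\mu$. The third bound follows from
$|r(\lambda)(\lambda-x)|\le\ell$, and the last from $\|\cR\|\le p_*^{-2}$. \qed

\section{Bulk universality of local eigenvalue statistics}

\subsection{Generalities}

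Let $F$ be a bounded continuous function on $(0,\infty)^l$ that is invariant under
dilations, for instance a function of the ratio of two spacings. Put
\[
F_i=F(\lambda_{i+1}-\lambda_i,\dots,\lambda_{i+l}-\lambda_{i+l-1}),
\]
and $F_i=0$ for $i>N-l$. Let $\mathrm{Sine}_\beta$ be the bulk limit of the GOE or
GUE, with unit intensity. This process is ergodic, so the average of $F$ over its
consecutive points converges to a constant $F_\beta$, the Palm expectation of $F$.

\begin{theorem}\label{t:main}
Let $\beta\in\{1,2\}$ and let $H$ satisfy \eqref{law}--\eqref{cond}. Then for every
$F$ as above
\[
\lim_{N\to\infty}\E\Big|\frac1N\sum_{i=1}^NF_i-F_\beta\Big|=0,
\]
uniformly over all laws with a given $K$. In particular, this holds if $H$ is
uniformly distributed in an arbitrary isotropic convex body in $\cM$.
\end{theorem}

The theorem concerns all but $o(N)$ labels and requires no unfolding. We do not
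prove a statement at a prescribed energy or label, a bound on the local density of
states, or a rate of convergence.

We use the following facts on deformed Gaussian ensembles.

\begin{proposition}\label{p:def}
Let $D$ be any $R\times R$ matrix of the symmetry class, let $G$ be the $R\times R$
Gaussian matrix, and let $\rho_D$ be the density of the free convolution of the
Normalized Counting Measure of $D$ with the semicircle law.

(i) $\rho_D\le1/\pi$, and $\rho_D$ is H\"older of order $1/3$ with an absolute
constant \cite{Bi}. Uniformly in $D$, the Stieltjes transforms of $\rho_D$ and of the
Normalized Counting Measure of $D+G$ differ at $\zeta$, $0<\Im\zeta\le10$, by
$O(R^{-1/2}(\Im\zeta)^{-C})$ in mean square (see \cite{PSbook}).

(ii) For any $\gamma>0$ the eigenvalues of $R\rho_D(z)(D+G-z)$ converge in
distribution to $\mathrm{Sine}_\beta$ as $R\to\infty$, uniformly in $D$ and $z$ with
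$\rho_D(z)\ge\gamma$.
\end{proposition}

Assertion (ii) is a consequence of \cite[Theorem 2.2]{LSY}. That theorem gives
convergence of all correlation functions of $D'+\sqrt tG'$ at the energy $z$, for
$t=R^{-a}$ with a small $a>0$, under two conditions: $\|D'\|\le R^C$, and the
imaginary part of the Stieltjes transform of $D'$ is bounded above and below for
$|\Re\zeta-z|\le R^{-a/4}$, $R^{-2a}\le\Im\zeta\le10$. Write $D+G=D'+\sqrt tG'$ with
$D'=D+\sqrt{1-t}\,G''$. By (i), the second condition holds with probability tending
to one, and the density given by the theorem is $\rho_D(z)+o(1)$. For the first
condition, eigenvalues of $D$ farther than $R^{10}$ from $z$ may be moved to that
distance. By the Schur formula this shifts the eigenvalues of $D+G$ near $z$ by
$O(R^{-9})$.

\subsection{Proof of basic results}

Fix $I,s$ as in \eqref{win} and $T\ge1$. Put
\[
g=\ell_0/Np_0,\qquad t_0=NT^2g^2 ,
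\]
so that $g$ is comparable with the mean spacing in $I$. We will construct a
$\sigma$-field $\cG$ such that the law of $H$ given $\cG$ is in $\LC(s)$. It
contains an independent variable $\vartheta$, uniform on $[1,2]$, and we call
$t_i=\vartheta2^{-i}t_0$, $i\ge1$, the \emph{grid times}. Once $\cG$ is constructed,
$H_t$ is formed with a new Brownian motion, $\cF_t=\cG\vee\sigma(H_u,u\ge t)$, and
$\cC_t,\cB_t$ refer to this filtration.

Given $\eta>0$, call a label \emph{stiff} if it belongs to a set $J$ of consecutive
labels whose eigenvalues lie in $2I$ and have diameter at most $20Tg$, and such that
\[
\tr(\cP_J\cB_t)>\eta(|J|/N)^2\quad\text{for some grid time }t .
\]

\begin{theorem}\label{t:stiff}
Given $\eta$ and $T$, take $\delta_0$ and then $\eps$ in \eqref{win} small enough,
depending only on these data. Then there is $\cG$ such that, for large $N$, the
expected number of stiff labels is at most $\eta Np_0$.
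\end{theorem}

We need three more lemmas.

\begin{lemma}\label{l:cut}
Let $H\in\LC(s)$ and let $\cP$ be an orthogonal projection of rank $m$ in $\cM$. There
is a $\sigma$-field $\cG$ such that the law of $H$ given $\cG$ is in $\LC(s)$, is
supported on an affine subspace of dimension at most $m$, and
$\E\{\cP H|\cG\}=\E\,\cP H$.
\end{lemma}

\begin{lemma}\label{l:split}
Let $H\in\LC(t)$ and $\Sigma(H)=t(1-\cB)$. For any orthogonal projection $\cP$ one can
write $H=D+\sqrt t\,\cP G+e$, with $D$ independent of $\cP G$ and
$\E\|e\|_2^2\le t\tr\cP\cB$.
\end{lemma}

\begin{lemma}\label{l:block}
Let $X_0=D+G_E$, where $D\in\cM$ is non random, $\dim E=R$, and $G_E$ is the
$R\times R$ Gaussian matrix acting on $E$. The following holds uniformly in $N,D,E$.

(i) If $f\ge0$ has bounded Lipschitz constant and support of bounded diameter, then
$\E\Tr P_Ef(X_0)\le\pi^{-1}R\int f+o(R)$ as $R\to\infty$.

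(ii) Let $0\le F\le1$, $\theta>0$ and $C_0\ge1$. If $\gamma$ is small enough and then $R$
is large enough, the following is true. Let $X=X_0+e$ have eigenvalues $x_i$, let
$1\le\ell\le C_0\gamma^{-1/2}$, and suppose that
\[
\E\Tr e^2\le R^{-4},\qquad\E\sum_i|r(x_i)|^2\le C_0R,\qquad
\E\Tr P_E^\perp\one_{I(x,4\ell)}(X)\le C_0\sqrt\gamma R .
\]
Then $\E\sum_{x_i\in I(x,2\ell)}F_i\le C(C_0)(F_\beta+\theta)R$, where $F_i$ refers to $X$.
\end{lemma}

\pf{Theorem \ref{t:stiff}} \emph{Step 1: construction of $\cG$.} Consider first the
filtration of Section 2. Let $H^\flat$ be a conditionally independent copy of $H$ given
$\cF_s$, and let $E$ be its spectral subspace for $5I$. Apply Lemma \ref{l:cut} with
$\cP=\cP_E$, conditionally on $\cF_s$ and $H^\flat$, and let $\cG$ contain all these data
and $\vartheta$. Put $\Sigma=s^{-1}\Sigma(H|\cG)\le1$. The cutting does not change the mean
conditional variance of $\cP_EH$. Hence \eqref{win} and Lemma \ref{l:rep} give
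\begin{equation}\label{piece}
\E\tr\cP_E(1-\Sigma)\le\eps p_0^2,\qquad
\E\tau(P_E^\perp\one_{4I}(H))\lesssim\delta_0p_0 .
\end{equation}

Choose disjoint sets $J$ as in the definition of stiffness, with grid times $t_J$, that
cover at least half of the stiff labels. Put $y_J=(N/|J|)^{1/2}\cP_JG_J$, with independent
copies $G_J$ of $G$, and $y=\sum y_J$. Then $y=\cP_{2I}y$ is near-diagonal, and
$\E\|y\|_2^2+\E\|y\|_4^4\lesssim p_0$. The mean of $\langle y_J,\cB_{t_J}y_J\rangle$ over $G_J$
exceeds $\eta|J|/N$. So it suffices to prove that
\begin{equation}\label{goal}
\E\sum_J\langle y_J,\cB_{t_J}y_J\rangle\le\eta^2p_0/2 .
\end{equation}

\emph{Step 2: ergodicity on a piece.} We claim that for every $c_0>0$ and all small
$\delta_0$ there is $\eps_1>0$ such that, if $\eps\le\eps_1$, then for random subspaces $L$
\begin{equation}\label{ergp}
\E\dd(L)+\cI(L;H|\cG)\le\eps_1p_0^2\quad\Longrightarrow\quad
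\limsup\E\|\Pi_Ly\|_2^2\le c_0p_0 .
\end{equation}
Suppose not. Lemma \ref{l:quant} with $\alpha=1$ and a truncation give a matrix $A$ with
$\cI(A;H|\cG)\le2\eps_1p_0^2$, to which Lemma \ref{l:freeze}(i) applies with
$\Lambda=\Lambda(c_0)$. Within this step the constants depend on $\Lambda$. We choose $\delta$,
$\delta_0$, $k$ and $\eps_1$ in this order.

As in \eqref{cell}, $\int_{\overline{2I}}|r(\lambda)|^2p^{-1}\mu(dx)\lesssim1$. Averaging over
$\Omega$ and using \eqref{piece}, we find $(x,\ell)\in\Omega$ with
$\E\tau(P_E^\perp|r|^2\one_{4I}(H))\lesssim\delta_0p$. The contribution of the complement of
$4I$ is $\lesssim p_0\ell^2/\ell_0^2\lesssim e^{-k}p$. Therefore
\[
\E\|\cT(1-\cP_E)\|_*^2\lesssim(\delta_0+e^{-k})p^2 .
\]
Also $t=\delta\ell^2/p\le\delta s$ for large $k$. Now replace $H$ by the matrix $H'$ of
Proposition \ref{p:tools}(iii) for $A$ and $\cG$. Since
$\E\|H-H'\|_2^2\le4s\eps_1p_0^2$ and $p\gtrsim e^{-4k}p_0$, \eqref{stab} shows that for small
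$\eps_1$ the bounds \eqref{Omega} and the last display persist, up to a factor $2$.
Adjoining $A$ to $\cF_t$ no longer changes the conditional law. So Lemma
\ref{l:freeze}(ii) gives $\E\|\cT\cC_t^{1/2}\|_*^2\lesssim\delta p^2$.

On the other hand, $\cB_t\le\cB'+t/s$, where $\cB'=1-(1+t/s)\cC_t$. By Proposition
\ref{p:tools}(iv) and \eqref{piece}, $0\le\cB'\le1$ and $\E\tr\cP_E\cB'\le\eps p_0^2$. Hence
\[
\E\|\cT\|_*^2=\E\|\cT\cC_t^{1/2}\|_*^2+\E\|\cT\cB_t^{1/2}\|_*^2
\lesssim(\delta+\delta_0+e^{-k})p^2+\eps p_0^2 .
\]
This contradicts $\E\|\cT\|_*^2\gtrsim p^2$ and proves \eqref{ergp}.

\emph{Step 3: proof of \eqref{goal}.} Outside a $\cG$-measurable event of probability
$\sqrt\eps+o(1)$ we have $\tr\cP_E\asymp p_0^2$ and $\tr\cP_E(1-\Sigma)\le\sqrt\eps p_0^2$. The
exceptional event contributes $O(\sqrt\eps p_0)$ to \eqref{goal}, and we discard it. The
conditional law of $H$ lives in dimension at most $\operatorname{rank}\cP_E$. So Lemma
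\ref{l:walls} applies on its support to $H/\sigma\sqrt s$, with time $t/s$, $\kappa=1$,
$\varpi\lesssim\sqrt\eps$, and with $U$ the spectral subspace of $\Sigma$ for $[1/2,1]$.

For each $i\ge1$ apply that lemma to the times $t\in[2^{-i}t_0,2^{1-i}t_0]$, with $\nu i^3$ in
place of $\nu$ and with independent auxiliary vectors. Let $L\subset U$ be the sum of the
subspaces obtained at the grid times, and let $\Pi=\Pi_{U\ominus L}$. Given $\cG$ and the path
$(H_t)$, these subspaces are independent, so their informations add up to an upper bound
for that of $L$. Averaging over $\vartheta$, we get
\[
\E\dd(L)+\cI(L;H|\cG)\lesssim\nu^{-1/2}p_0^2,\qquad
\E\|\cB_{t_i}\Pi\|_*^2\lesssim2^{-i}\frac{t_0}s\,p_0^2\Big(\eps\nu^2i^6+\frac{t_0}s\Big),
\]
where $t_0/s\le9T^2/Np_0\delta_0$. Put $\cR_i=\sum_{J:\,t_J=t_i}(N/|J|)\cP_J$. Then
$\|\cR_i\|_*^2$ is at most twice the number of sets $J$, so $\E\|\cR_i\|_*^2\lesssim Np_0$. The
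left side of \eqref{goal} is at most
\begin{equation}\label{three}
3\E\|\Pi_U^\perp y\|_2^2+3\E\|\Pi_Ly\|_2^2+3\sum_i\E\|\cR_i\|_*\|\cB_{t_i}\Pi\|_* .
\end{equation}
The last sum is $\lesssim T\delta_0^{-1/2}\nu\sqrt\eps\,p_0+o(1)$. The middle term is bounded by
\eqref{ergp} if $\nu$ is large. For the first term note that
$\tr\cP_E\Pi_U^\perp\le2\sqrt\eps p_0^2$. Let $L'$ be the spectral subspace of
$\cP_E\Pi_U^\perp\cP_E$ for $[\eps^{1/4},1]$. It is $\cG$-measurable,
$\dd(L')\le2\eps^{1/4}p_0^2$, and
\[
\|\Pi_U^\perp y\|_2\le\|(1-\cP_E)y\|_2+\|\Pi_{L'}y\|_2+\eps^{1/8}\|y\|_2 .
\]
Here $\E\|(1-\cP_E)y\|_2^2\lesssim\delta_0p_0$ by \eqref{piece}, and \eqref{ergp} applies to
$L'$. Choosing $c_0$, $\delta_0$, $\nu$ and $\eps$ in this order, we obtain \eqref{goal}. \qed

\pf{Theorem \ref{t:main}} It suffices to show that, for $0\le F\le1$,
\begin{equation}\label{red}
\limsup N^{-1}\E\sum_iF_i\lesssim F_\beta^{1/2}
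\end{equation}
with a constant independent of $F$ and $l$. Indeed, we can apply \eqref{red} to a multiple of
$|n^{-1}(F_i+\dots+F_{i+n-1})-F_\beta|$, whose Palm expectation tends to zero as $n\to\infty$ by
ergodicity. Uniformity in the law follows because the sequence of laws is arbitrary.

Along a subsequence, $N^{-1}\E\sum F_i\delta_{\lambda_i}$ converges to a measure with a bounded
density with respect to $\mu$. Fix $\theta\in(0,1)$. By the differentiation theorem and Theorem
\ref{t:win}, it is enough to prove that, for suitable $\delta_0,\eps$ and every window
\eqref{win},
\begin{equation}\label{red2}
\limsup N^{-1}\E\sum_{\lambda_i\in I}F_i\lesssim(F_\beta+\theta)^{1/2}p_0 .
\end{equation}
We choose the parameters in the following order: $\gamma\le\theta^2$ small; $\alpha=c_*\sqrt\gamma$,
with a small absolute constant $c_*$; powers of two $R_0\ll R_1$, both large; $T=R_1/\theta$; $\eta$
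small; and $\delta_0,\eps$ from Theorem \ref{t:stiff}. With probability tending to one, the labels
of the eigenvalues in $2I$ lie in a non random set of $O(Np_0)$ labels. All counts below are taken
in this set.

The local spacing need not be of order $1/N$, so we attach a scale to each label. Let $d_{j,M}$ be
the $M$th smallest of the numbers $|\lambda_i-\lambda_j|$, with $d_{j,M}=\infty$ for $M>N$. For
powers of two $M\in[R_0,4N]$ put
\[
w_{j,M}=\min\Big\{Tg,\ \min_{M'\ge M}d_{j,M'}(M/M')^{2/3}\Big\},
\]
where $M'$ also runs over powers of two. Call $(j,M)$ \emph{regular} if $d_{j,M/4}\le w_{j,M}$, and
\emph{collapsed} if $d_{j,M/4}\le\alpha w_{j,M}$.

\emph{Step 1: stopping times.} The functions $\lambda_j$, $d_{j,M/4}$, $w_{j,M}$ are $2$-Lipschitz for
$\|\cdot\|$. Let $t'$ be the largest time at which the continuous martingale
$\E\{w_{j,M}|\cF_t\}$ equals $(Mt/\gamma N)^{1/2}$. It exists and is less than $t_0/2$, since
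$0<w_{j,M}\le Tg$. Let $t=t_{j,M}$ be the largest grid time not exceeding $t'$. Both are stopping
times for the filtration run with decreasing $t$. Denote by $x,\bar d,\ell$ the conditional means of
$\lambda_j,d_{j,M/4},w_{j,M}$ given $\cF_t$. The conditional variances at times $t'$ and $t$ are
$O(t/N)$. So, outside an event of probability $O(1/M)$,
\begin{equation}\label{ell}
1/2\le\ell\,(Mt/\gamma N)^{-1/2}\le2,
\end{equation}
and the three functions are within $\alpha\ell/4$ of their conditional means.

Call $(j,M)$ \emph{admissible} if \eqref{ell} holds, $x\in\frac32I$, $\bar d\le\frac32\ell$, and
$\Pb\{j\text{ is stiff}\,|\cF_t\}\le\sqrt\eta$. This event is $\cF_t$-measurable. Sum the bound
$O(1/M)$ over $M$, and use Theorem \ref{t:stiff} with Doob's inequality. We see that, apart from an
exceptional set of labels of expected size $\lesssim(R_0^{-1}+\sqrt\eta)Np_0$, every $j$ with
$\lambda_j\in\frac54I$ has two properties: each regular $(j,M)$ is admissible, and each collapsed
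$(j,M)$ is admissible with $\bar d\le2\alpha\ell$.

\emph{Step 2: the Gaussian component.} Condition on $\cF_t$ and let $(j,M)$ be admissible. With
probability $1-O(1/M)$,
\begin{equation}\label{core}
I(x,\bar d+\alpha\ell)\subset I(x,2\ell)\text{ contains $\lambda_j$ and at least $M/4$ eigenvalues.}
\end{equation}
For $M'\ge M$, the $M'$th smallest of the numbers $|\lambda_i-x|$ has mean at least
$\ell(M'/M)^{2/3}-O(\sqrt{t/N})$. It falls below $\frac12\ell(M'/M)^{2/3}$ with probability at most
$\exp\{-cM(M'/M)^{4/3}\}$. Summing over $M'$, we get
\begin{equation}\label{count}
\E\Big(\sum_i|r(\lambda_i)|^2\Big)^2\lesssim M^2 .
\end{equation}
Let $H'$ be a conditionally independent copy of $H$, let $E$ be its spectral subspace for
$I(x,5\ell)$, and $R=\dim E$. By Lemma \ref{l:rep}, \eqref{ell} and \eqref{count},
$\E\Tr P_E^\perp\one_{I(x,4\ell)}(H)\lesssim\gamma M$. The pair $(H',\cB_t)$ has the same law as
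$(H,\cB_t)$, and $\ell\le Tg$. So the bound on the probability that $j$ is stiff applies to $E$.
Thus, for $H'$ outside an event of probability $O(\sqrt\gamma+M^{-1}+\sqrt\eta)$,
\begin{equation}\label{good}
R\asymp M,\qquad\E\{\Tr P_E^\perp\one_{I(x,4\ell)}(H)|H'\}\le\sqrt\gamma M,\qquad
\tr\cP_E\cB_t\le\eta(R/N)^2 .
\end{equation}
Fix such an $H'$ and measure energies in units of $\sqrt{tR/N}$. By Lemma \ref{l:split},
\begin{equation}\label{split}
H=D+G_E+e,\qquad\E\Tr e^2\le\eta R,\qquad\ell\asymp\gamma^{-1/2},
\end{equation}
where $D$ is independent of $G_E$. Lemma \ref{l:block} remains valid for such a random $D$, as we
note in its proof.

\emph{Step 3: collapsed labels are rare.} We show that an admissible pair cannot have
$\bar d\le2\alpha\ell$. Let $f$ be piecewise linear, equal to $1$ on $I(x,3\alpha\ell)$ and to $0$
outside $I(x,4\alpha\ell)$. In the units of \eqref{split}, $\alpha\ell\asymp c_*$. By \eqref{core} and
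\eqref{good}, $\E\Tr P_Ef(H)\ge M/8$. By \eqref{split} and Lemma \ref{l:block}(i), the same quantity
is $\lesssim(c_*+\sqrt\eta/c_*)M+o(M)$. This is impossible for our choice of parameters. Hence the
set $\mathcal X$ of labels $j$ with $\lambda_j\in\frac54I$ and some collapsed $(j,M)$ has expected
size $\lesssim(R_0^{-1}+\sqrt\eta)Np_0\le\theta Np_0$.

\emph{Step 4: most labels are regular for some $M\le R_1$.} This step is deterministic. The sum of
$\lambda_{i+R_0}-\lambda_i$ inside $I$ is at most $2R_0\ell_0$. So all but $O(\theta Np_0)$ labels with
$\lambda_i\in I$ have $d_{i,R_0}\le R_0g/\theta$. For such a label let $M$ minimize
$d_{i,M}M^{-2/3}$ over the powers of two $M\ge R_0$, and put $d=d_{i,M}$. Then
\begin{equation}\label{sat}
d(R_0/M)^{2/3}\le d_{i,R_0}\le R_0g/\theta .
\end{equation}
If $M\le R_1$, then $d\le Tg$ and $w_{i,M}=d$, so $(i,M)$ is regular.

Let $M>R_1$, and let $J_i$ be the interval of the $M$ labels nearest to $i$ in energy. Since
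$d=O(N^{-1/3})$, their eigenvalues lie in $\frac54I$. For $j\in J_i$ we have $d_{j,M}\le2d$. For
$M'\ge4M$ we have $d_{j,M'}\ge d((M'/M)^{2/3}-1)$, so $w_{j,4M}\ge\min(d,Tg)$. If $j\notin\mathcal X$,
then $d_{j,M}>\alpha w_{j,4M}$. Together with \eqref{sat} this gives
\[
d_{j,M}/2\le d\le d_{j,M}/\alpha\qquad\text{or}\qquad Tg\le d\le Tg(M/R_0)^{2/3}.
\]
Thus, given $j\notin\mathcal X$ and $M$, the number $d$ lies in one of $O(\log(M/\alpha R_0))$ dyadic
ranges. For each range, the first inequality in \eqref{sat} allows only $O(R_0(M/R_0)^{2/3})$ labels
$i$ within distance $d$ of $\lambda_j$. We count the pairs $(i,j)$. The number of $i$ for which at
least half of $J_i$ is outside $\mathcal X$ is
\[
\lesssim Np_0\sum_{M>R_1}(R_0/M)^{1/3}\log(M/\alpha R_0)\le\theta Np_0,
\]
if $R_1/R_0$ is large. The other intervals $J_i$ cover at most $4|\mathcal X|$ labels. So all but
$O(\theta Np_0)$ labels in $I$, in expectation, are regular for some $M\in[R_0,R_1]$.

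\emph{Step 5: conclusion.} Let $(j,M)$ be admissible and $M\le R_1$. If $\eta$ is small in terms of
$R_1$, then $\eta R\le R^{-4}$ in \eqref{split}. By \eqref{count} and \eqref{good}, Lemma
\ref{l:block}(ii) applies. For the exceptional $H'$ we use \eqref{count} alone. This gives
\begin{equation}\label{local}
\E\Big\{\sum_{\lambda_i\in I(x,2\ell)}F_i\,\Big|\,\cF_t\Big\}\lesssim(F_\beta+\theta)M .
\end{equation}
For each $j$ choose, among the admissible $M\le R_1$, the one with the largest $t_{j,M}$, and the
smallest such $M$ in case of a tie. The event that $M$ is chosen is $\cF_{t_{j,M}}$-measurable. Let
$W_j$ be the set of labels of the eigenvalues in the corresponding interval $I(x,2\ell)$. Put
$\kappa=(F_\beta+\theta)^{1/2}$. By Steps 1 and 4, \eqref{core}, \eqref{local} and Markov's inequality,
all but $O(\kappa Np_0)$ labels $j$ in $I$, in expectation, have $j\in W_j$ and
$\sum_{i\in W_j}F_i\le\kappa|W_j|$. Cover these labels by the intervals $W_j$ with overlap at most two.
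Their eigenvalues lie in $2I$, and \eqref{red2} follows. \qed

\subsection{Auxiliary results for Theorem \ref{t:main}}

\pf{Lemma \ref{l:cut}} We cut repeatedly by hyperplanes. Consider the current conditional law, with
mean $a$, and let $v$ be the $(m+1)$st largest eigenvalue of its covariance. If $v=0$ we stop.
Otherwise, on the unit sphere of the span of the top $m+1$ eigenvectors, the map
\[
\xi\mapsto\E\{\cP(H-a)\one_{\langle\xi,H-a\rangle>0}\}\in\operatorname{ran}\cP
\]
is continuous and odd. By the Borsuk--Ulam theorem it has a zero $\xi$. Reveal the sign of
$\langle\xi,H-a\rangle$. Both new laws are in $\LC(s)$ and have the same mean of $\cP H$ as before. The
expected trace of the covariance decreases by at least $(\E|\langle\xi,H-a\rangle|)^2\gtrsim v$, because
a one-dimensional log-concave law has comparable first and second moments. Hence the sum of $\E v$ over
all steps is finite, and $v\to0$ almost surely. Let $\cG$ be generated by all the signs. By martingale
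convergence, the conditional laws and their covariances converge to those given $\cG$. The class
$\LC(s)$ is closed under weak limits, and the lemma follows. If the initial law depends on parameters,
the zeros can be selected measurably. \qed

\pf{Lemma \ref{l:split}} Write $H=\Xi(\sqrt tG)$ as in Proposition \ref{p:tools}(ii), and put
$D=\E\{H|(1-\cP)G\}$. The Gaussian Poincar\'e inequality in the variable $\cP G$ gives
\[
\E\|e\|_2^2\le t\E\|(1-D\Xi)\cP\|_*^2\le t\E\tr\cP(1-D\Xi).
\]
The same inequality for $\cP H$ gives $\tr\cP(1-\cB)\le\E\|\cP D\Xi\|_*^2\le\E\tr\cP D\Xi$. \qed

\pf{Lemma \ref{l:block}} Write $P=P_E$. For all but finitely many real $z$, the Schur formula gives
\[
P(X_0-z)^{-1}P=(D_z+G_E-z)^{-1}\quad\text{on }E,
\]
where $D_z$ is a self-adjoint matrix on $E$ determined by $D$ and $z$. Put $\rho(z)=\rho_{D_z}(z)\le1/\pi$.

(i) Let $\xi(z)$ be the number of eigenvalues of $D_z+G_E$ in $[z,z+h)$. By the additivity of inertia
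for Schur complements, $\xi(z)$ is the number of eigenvalues of $X_0-hP$ below $z$ minus that of $X_0$.
Hence
\[
\int f\xi\,dz=\int_0^h\Tr Pf(X_0-uP)\,du=h\Tr Pf(X_0)+O(h^2R).
\]
By Proposition \ref{p:def}(i), $\E\xi(z)=hR(\rho(z)+O(h^{1/3}))+o(R)$, uniformly in $z$. Letting
$R\to\infty$ and then $h\to0$, we obtain
\begin{equation}\label{mass}
\E\Tr Pf(X_0)=R\int f\rho\,dz+o(R),
\end{equation}
which proves (i).

(ii) We may assume $\theta$ small. Let $f$ be piecewise linear, equal to $1$ on $I(x,2\ell)$ and to $0$
outside $I(x,3\ell)$. Lipschitz functions of matrices are Lipschitz for the Hilbert--Schmidt norm. So
\eqref{mass} and the hypotheses give
\begin{equation}\label{mass2}
\E\sum_if(x_i)=R\int f\rho\,dz+O(\sqrt\gamma R)+o(R).
\end{equation}
For the same reason the last two hypotheses hold for $X_0$, with a larger constant and with
$I(x,7\ell/2)$ in place of $I(x,4\ell)$. Let $x_i^0,v_i$ be the eigenvalues and unit eigenvectors of $X_0$.
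Put $l_i=|P^\perp v_i|^2$ and
\[
\Delta(z)=\sum_i\frac{l_i}{(x_i^0-z)^2},\qquad\text{so that}\qquad
\|(X_0-z)^{-1}-P(X_0-z)^{-1}P\|\le2\sqrt{\Delta(z)} .
\]
For $z\in I(x,3\ell)$, the eigenvalues outside $I(x,7\ell/2)$ contribute $O(R)$ to $\E\Delta(z)$. For the
others, $\E\sum\sqrt{l_i}\lesssim\gamma^{1/4}R$. Their contribution exceeds a level $b^2$ on a set of
length $\lesssim b^{-1}\sum\sqrt{l_i}$, as one sees by removing the intervals $I(x_i^0,\sqrt{l_i}/b)$ and
using Markov's inequality. We apply this with $b\asymp\gamma^{1/8}R\rho(z)$, separately for each dyadic
range of $\rho(z)\in[\gamma,1]$. Since $\gamma\ell\lesssim\sqrt\gamma$, we obtain
\begin{equation}\label{Delta}
\int f(z)\rho(z)\,\Pb\big\{\rho(z)<\gamma\text{ or }\sqrt{\Delta(z)}>\gamma^{1/8}R\rho(z)\big\}\,dz
\lesssim\gamma^{1/8}\log(1/\gamma)+o(1).
\end{equation}

Fix a large $n$, depending on $F$ and $\theta$. For $\rho(z)\ge\gamma$ let $I_z\ni z$ be the dyadic interval
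with $n\le R\rho(z)|I_z|<2n$. Call $z$ \emph{good} if two conditions hold. First, every dyadic
$I'\subset I_z$ with $|I'|\ge|I_z|/8$ contains between $(1-\theta)R\rho(z)|I'|$ and $(1+\theta)R\rho(z)|I'|$
eigenvalues of $X$. Second, the average of $F_i$ over $x_i\in I_z$ is at most $F_\beta+\theta$.

By Proposition \ref{p:def}(ii) and ergodicity, the eigenvalues of $D_z+G_E$ have these two properties, with
room to spare, with probability at least $1-\theta$. Outside the event in \eqref{Delta}, Weyl's inequality
for the two resolvents shows that the reciprocals of the rescaled eigenvalues $R\rho(z)(x_i^0-z)$ differ
from those of $D_z+G_E$ by at most $2\gamma^{1/8}$. Also $\|e\|=o(1/R)$ in probability. So for small $\gamma$
and large $R$
\begin{equation}\label{goodz}
\int f(z)\rho(z)\,\Pb\{z\text{ is not good}\}\,dz\lesssim\theta .
\end{equation}

Let $z,z'$ be good and $I_{z'}\subset I_z$. Then $|I_{z'}|\ge|I_z|/8$. Otherwise an eighth of $I_z$ would
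contain at least $(1-\theta)n$ and at most $(1+\theta)n/4$ eigenvalues. It follows that
$\rho(z')\le(1+3\theta)\rho(z)$. Thus each maximal interval $I_z$ with $z$ good contains at least
$(1-C\theta)R\int\rho$ eigenvalues, the integral being taken over its good points. On such an interval $f$ is
constant up to $o(1)$. By \eqref{mass2} and \eqref{goodz}, the eigenvalues outside the maximal intervals have
expected total $f$-weight $O(\theta R)$. Inside them the average of $F_i$ is at most $F_\beta+\theta$. This
proves (ii).

All estimates above are either uniform in $D$ or linear in the quantities bounded by the hypotheses, and
$\E\sum\sqrt{l_i}$ was bounded by the Schwarz inequality. They may therefore be averaged over a random $D$
independent of $G_E$, with $\rho$ depending on $D$. \qed

\end{document}
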